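\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{enumitem}
\usepackage{natbib}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{example}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\ind}{\mathbf 1}
\newcommand{\iu}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
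\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\inner}[1]{\langle #1\rangle}
\newcommand{\len}{\operatorname{len}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Density of states of the planar Anderson model]{Smoothness of the density of states for the planar Anderson model at every disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the density of states of the Anderson model on $\Z^2$ is infinitely differentiable at every energy and for every strength of the disorder. The single-site law may be uniform, or may have any compactly supported density that is continuous almost everywhere. This answers the two-dimensional case of a question posed by Simon in 1984. For Gaussian disorder of any variance, the density of states is analytic in a strip, and the mean Green function decays exponentially up to the real axis. Localization is not used, and arbitrary magnetic fields are allowed. The proof expands the mean propagator over trajectories. Haar coordinates and a bitwise martingale show that every trajectory of bounded mean speed is nearly straight at some scale. The trajectories then fit into so few thin tubes that a small imaginary shift of the potential along each tube outweighs their number.
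\end{abstract}

\maketitle

\section{Introduction}
We study the regularity of the density of states of two-dimensional random Schr\"odinger operators. Let $H=A+V$ act on $\ell^2(\Z^2)$, where $A$ is the adjacency matrix and the potentials $V_x$ are independent and uniform on $[-\lambda,\lambda]$. For every $\lambda>0$ we show that
\begin{equation*}
\big\|\E\, e^{-\iu tH}\delta_0\big\|=O(t^{-p})\quad\text{as }t\to\infty,\ \text{for every }p.
\end{equation*}
It follows that the integrated density of states $\cN(E)=\E\inner{\delta_0,\ind_{(-\infty,E]}(H)\delta_0}$ is a $C^\infty$ function on the whole line. In every dimension, $\cN$ is log-H\"older continuous \citep{craig}, and it is Lipschitz when the single-site law has a bounded density \citep{wegner}. \citet[Problem 12C]{simon} asked whether it is $C^\infty$ at all couplings. In dimension one the answer is yes \citep{simontaylor,campanino}, and there are similar results on strips \citep{speis}. Those proofs use transfer matrices of fixed size and do not extend to the plane.

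In dimension two and higher, smoothness is known in special regimes. \citet{cfs} proved analyticity at large disorder or large energy for suitable analytic laws, \citet{bckp} proved smoothness at large disorder for a wider class, and \citet{dkm} proved it for smooth single-site densities in the region of exponential localization. The Cauchy law is exactly solvable \citep{lloyd}. At weak disorder, \citet{mpr}, \citet{poirot} and \citet{bdh} control the Green function when the distance of the energy from the real axis is a power of the coupling. For a Gaussian ensemble of planar band matrices with large band width, \citet{lager} prove smoothness by supersymmetry. Three features distinguish our result from these. First, it has no large or small parameter and covers all energies. Second, it does not rest on localization, and it applies to quantum Hall systems in which localization must fail somewhere. Third, the density of states is smooth even when the single-site density is not. We know of no earlier proof that the density of states of the planar model with uniform or Gaussian disorder is even continuous at all couplings and energies. Dimensions three and higher are not covered here; see \S\ref{ssc:optimality}.

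Our main result is Theorem~\ref{thm:main}. Its proof starts from a balance that is special to the plane. Give the potential an imaginary part $-a/\tau$ on a square with side of order $\tau$. This costs a factor $e^{Ca^2}$ in the disorder average, and it damps a wave in the square by $e^{-ca}$ in time $\tau$. For small $a$ there is a net gain, whatever $\tau$ is. The gain is far too small, however, to pay for choosing the next square along a coarse-grained trajectory.

We overcome this with a dyadic argument resembling the one that \citet{bk} use for strong approximation of random fields. They control all partial sums at once through Haar coordinates, and they reveal the randomness one binary digit at a time, so that each martingale increment is a fair sign times a predictable vector. We apply similar devices to the increments of a trajectory, the digits now being those of a uniformly random time; their Gaussian coupling is not needed. The resulting martingale shows that, for any given $M$, there is a scale at which the trajectory is mostly straight for $M$ consecutive squares. Describing a straight piece costs a power of $M$, whereas the damping along it is exponential in $M$.

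Several other ingredients have precedents. Finding a scale at which a curve is flat is the principle of quantitative differentiation \citep{dorronsoro,jones}. Imaginary shifts at quadratic cost go back to \citet{mcbryan}, and contours of integration for the potential are deformed in \citet{cfs}. Changing the disorder only along a coarse-grained trajectory is familiar from directed polymers \citep{lacoin}. For nonsmooth densities we combine the lattice unique continuation of \citet{delyon} with the resolvent criterion for observability of \citet{burq} and \citet{miller}.

\subsection{Organization of the paper}
Section~\ref{sec:main} gives the assumptions, the main theorem, examples and the limits of the result. Section~\ref{sec:proof} contains the main argument. Its geometric and dynamical inputs are proved in Appendices~\ref{sec:straight} and~\ref{sec:absorb}. The remaining lemmas are stated in Appendix~\ref{sec:aux} and proved in Appendix~\ref{sec:aux-proofs}.

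\subsection{Notation}
On $\R^2$ we use the Euclidean norm $|\cdot|$ and the norms $|\cdot|_1$ and $|\cdot|_\infty$. The coordinate vectors are $e_1,e_2$, and $\lfloor\cdot\rfloor$ acts coordinatewise. The standard basis of $\ell^2(\Z^2)$ is $(\delta_x)$, the inner product is linear in its second argument, and $\|\cdot\|$ is the norm of a vector or an operator. We write $O(y,x)=\inner{\delta_y,O\delta_x}$. Functions on $\Z^2$ are identified with multiplication operators, so $\ind_S$ is the projection onto $\ell^2(S)$. We put $\C_-=\{z\in\C:\im z\le0\}$. For real $\tau\ge1$, a \emph{$\tau$-cell} is a set
\[
\mathcal C_\tau(c)=\{u\in\Z^2:\lfloor u/\tau\rfloor=c\},\qquad c\in\Z^2.
\]
It has at most $4\tau^2$ sites.

\section{Smoothness and optimality}\label{sec:main}
Let $A$ be any deterministic self-adjoint operator on $\ell^2(\Z^2)$ with
\begin{equation}\label{eq:hopping}
|A(x,y)|=\ind\{|x-y|_1=1\}.
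\end{equation}
Thus $\|A\|\le4$, and the phases of $A$ describe an arbitrary magnetic field. Let $H=A+V$, where the $V_x$ are independent real random variables with common law $\mu$. The coupling constant is absorbed into $\mu$. Define the mean spectral measure and the mean Green function by
\[
\nu_x(\cdot)=\E\inner{\delta_x,\ind_{(\cdot)}(H)\delta_x},\qquad
G_z(y,x)=\E\inner{\delta_y,(H-z)^{-1}\delta_x},\quad \im z>0.
\]
For a zero or constant magnetic field, $\nu_x$ does not depend on $x$, and its distribution function is $\cN$.

\subsection{Assumptions on the single-site law}
Call a probability density $\rho$ \emph{regular} if it is $C^\infty$, all its derivatives are integrable, and $\int_{\{\rho>0\}}(\rho')^2/\rho<\infty$. Every $C_c^\infty$ density is regular, because $(\rho')^2\le2\rho\sup|\rho''|$. We consider three hypotheses.
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} $\mu$ has compact support and a density that is continuous almost everywhere.
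\item\label{A2} $\mu$ has a regular density.
\item\label{A3} $\mu$ is Gaussian with variance $\lambda^2>0$.
\end{enumerate}

\subsection{Main theorem}
\begin{theorem}\label{thm:main}
The following hold for all $x\in\Z^2$, with constants that do not depend on $x$ or $A$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Assume \ref{A1} or \ref{A2}. For every $p\in\N$ there is $C=C(\mu,p)$ such that
\begin{equation}\label{eq:main-a}
\big\|\E\,e^{-\iu tH}\delta_x\big\|\le C(1+t)^{-p},\qquad t\ge0.
\end{equation}
Consequently $\nu_x$ has a $C^\infty$ density on $\R$, and each of its derivatives is bounded.
\item Assume \ref{A3}. There are $C<\infty$ and $c\in(0,1]$, depending only on $\lambda$, such that
\begin{equation}\label{eq:main-b}
\big\|\E\,e^{-\iu tH}\delta_x\big\|\le Ce^{-ct},\qquad t\ge0.
\end{equation}
Consequently the density of $\nu_x$ extends holomorphically to the strip $|\im E|<c$.
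\end{enumerate}
\end{theorem}
Decay in time also gives decay in space.
\begin{corollary}\label{cor:green}
Under \ref{A1} or \ref{A2}, the function $z\mapsto G_z(y,x)$ and all its derivatives extend continuously to $\im z\ge0$, and for all integers $k,p\ge0$,
\[
\sup_{\im z\ge0}|\partial_z^kG_z(y,x)|\le C(\mu,k,p)\,(1+|x-y|_1)^{-p}.
\]
Under \ref{A3}, it extends holomorphically to $\im z>-c/2$, where $|G_z(y,x)|\le C(\lambda)e^{-c|x-y|_1/44}$.
\end{corollary}

\subsection{Examples}
\begin{example}[Uniform disorder]
The uniform law on $[-\lambda,\lambda]$ satisfies \ref{A1} for every $\lambda>0$. With $A$ the adjacency matrix, Theorem~\ref{thm:main}(a) gives $\cN\in C^\infty(\R)$. Thus any amount of disorder smooths both the logarithmic singularity of the free density of states at $0$ and its jumps at $\pm4$.
\end{example}

\begin{example}[Quantum Hall transitions]
Let $A$ have constant magnetic flux and a spectral gap with nonzero Hall conductance. Add uniform disorder that is too weak to close the gap. The Hall conductance is constant on intervals where the fractional moments of the Green function decay exponentially \citep{graf}, so this decay fails at some energy below the gap. By Theorem~\ref{thm:main}(a), the density of states is smooth through that energy as well.
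\end{example}

\begin{example}[Laws with atoms]
The proof of \eqref{eq:main-a} for a given $p$ uses \ref{A1} only through the decomposition \eqref{eq:split}, with one value $\eta=\eta(p,B)>0$, where $\supp\mu\subset[-B,B]$. It therefore covers every law $(1-\eta')\mu_1+\eta'\mu_2$ on $[-B,B]$ with $\eta'<\eta(p,B)$, where $\mu_1$ satisfies \ref{A1} and $\mu_2$ is arbitrary. For such a law and $p\ge2$, the density of states is $C^{p-2}$.
\end{example}

\subsection{Optimality and limitations}\label{ssc:optimality}
Under \ref{A1}, smoothness cannot be upgraded to analyticity on $\R$, and \eqref{eq:main-b} is false. Indeed, $\nu_x$ then has compact support, and a real analytic function with compact support vanishes. A lower bound on the hopping is also needed under \ref{A1}, since $A=0$ gives $\nu_x=\mu$. Under \ref{A2} and \ref{A3}, the proof uses only the upper bound in \eqref{eq:hopping}. In those cases it applies uniformly to the restrictions of $H$ to arbitrary subsets of $\Z^2$.

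At weak disorder our constant $c$ is exponentially small in a power of $1/\lambda$, and we do not expect it to be sharp. On $\Z^d$ the shift described in the introduction costs $\exp(Ca^2\tau^{d-2})$ and still gains only $e^{-ca}$. Since we must take $\tau$ large, the argument does not answer Simon's question for $d\ge3$.

\section{Proof of the main theorem}\label{sec:proof}
The argument has five parts.
\begin{itemize}
\item \textbf{Blocking} (\S\ref{ssc:blocking}): we write $e^{-\iu tH}\delta_x$ as a sum over trajectories, and fix nested partitions of time and space.
\item \textbf{A straight generation} (\S\ref{ssc:straight}): Theorem~\ref{thm:straight} finds a scale at which a trajectory is mostly straight. This sorts the trajectories into few classes, and the sum over each class is a product of bounded operators.
\item \textbf{Local absorption} (\S\ref{ssc:absorb}): Theorem~\ref{thm:absorb} shows that a weak imaginary potential shrinks each factor belonging to a straight piece.
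\item \textbf{From a real potential to an absorbing one} (\S\ref{ssc:shift}): Proposition~\ref{prop:shift} inserts this imaginary potential into the disorder average, at quadratic cost.
\item \textbf{Aggregation} (\S\ref{ssc:aggregation}): we choose the parameters and sum over the classes.
\end{itemize}

\subsection{Blocking}\label{ssc:blocking}
For $Z:\Z^2\to\C_-$ and $s\ge0$, put $U_Z(s)=e^{-\iu s(A+Z)}$. Its generator is a dissipative bounded perturbation of $-\iu Z$, so $U_Z$ is a contraction semigroup. By the perturbation series, $U_Z(s)$ is an entire function of any finitely many coordinates of $Z$.

Fix $x\in\Z^2$, $t\ge1$ and integers $n,m,J\ge1$. Set
\[
M=2^m,\qquad n_j=nM^j,\qquad T_j=t/n_j\quad(0\le j\le J).
\]
We always assume $T_J\ge1$. The $n_j$ intervals $[(k-1)T_j,kT_j]$, $1\le k\le n_j$, form \emph{generation $j$}. A \emph{trajectory} is a map $\gamma:\{0,T_J,2T_J,\ldots,t\}\to\Z^2$ with $\gamma(0)=x$. Its length and amplitude are
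\[
\len(\gamma)=\sum_{k=1}^{n_J}\big|\gamma(kT_J)-\gamma((k-1)T_J)\big|_1,\qquad
\alpha_Z(\gamma)=\prod_{k=1}^{n_J}U_Z(T_J)\big(\gamma(kT_J),\gamma((k-1)T_J)\big).
\]
Lemma~\ref{lem:speed}(a) gives $\sum_\gamma e^{\len(\gamma)}|\alpha_Z(\gamma)|\le e^{11t}$. Hence, for every set $\Gamma$ of trajectories, the sum
\[
\Psi_\Gamma(Z)=\sum_{\gamma\in\Gamma}\alpha_Z(\gamma)\,\delta_{\gamma(t)}
\]
converges absolutely. The set of all trajectories gives $U_Z(t)\delta_x$, and
\begin{equation}\label{eq:long}
\|\Psi_\Gamma(Z)\|\le e^{-19t}\qquad\text{if }\len(\gamma)>30t\text{ for every }\gamma\in\Gamma.
\end{equation}
This is the only place where we bound a sum of amplitudes term by term.

\subsection{A straight generation}\label{ssc:straight}
Fix $0\le j<J$ and write $\tau=T_{j+1}=T_j/M$. The \emph{skeleton} of $\gamma$ in generation $j$ is
\[
\sigma=(\sigma_0,\ldots,\sigma_{n_j}),\qquad \sigma_k=\lfloor\gamma(kT_j)/\tau\rfloor.
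\]
For $1\le k\le n_j$ and $0\le i<M$, the skeleton defines a point $z_{k,i}=(1-i/M)\sigma_{k-1}+(i/M)\sigma_k$ and two windows,
\[
S_{k,i}=\big\{u\in\Z^2:|\lfloor u/\tau\rfloor-z_{k,i}|_\infty\le2\big\},\qquad
S^+_{k,i}=\big\{u\in\Z^2:|\lfloor u/\tau\rfloor-z_{k,i}|_\infty\le32\big\}.
\]
The set $S^+_{k,i}$ is a union of at most $65^2$ $\tau$-cells. It contains every site within $\ell^1$ distance $30\tau$ of $S_{k,i}$.

Call the $k$th interval of generation $j$ \emph{straight} for $\gamma$ if
\begin{equation}\label{eq:straight}
\gamma\big((k-1)T_j+i\tau\big)\in S_{k,i}\qquad\text{for all }0\le i<M.
\end{equation}
Let $\cS\subset\{1,\ldots,n_j\}$ index the straight intervals. Call generation $j$ \emph{good} for $\gamma$ if
\begin{equation}\label{eq:good}
\sum_{k=1}^{n_j}|\sigma_k-\sigma_{k-1}|_1\le32Mn_j\qquad\text{and}\qquad|\cS|\ge n_j/2.
\end{equation}

\begin{theorem}\label{thm:straight}
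For every $m\ge1$ there is $J=J(m)$, independent of $t$ and $n$, such that every trajectory with $\len(\gamma)\le30t$ has a good generation $j<J$.
\end{theorem}
Appendix~\ref{sec:straight} proves this with the bitwise martingale. From now on $J=J(m)$.

If $\gamma$ has a good generation, give it the \emph{label} $(j,\sigma,\cS)$, where $j$ is its smallest good generation, and $\sigma$ and $\cS$ are its skeleton and straight set in that generation. A \emph{class} is the nonempty set of trajectories with a given label. Each class is described by its label alone:
\begin{equation}\label{eq:class}
\begin{gathered}
\text{if the label $(j,\sigma,\cS)$ occurs, then it is carried by every trajectory}\\
\text{whose skeleton and straight set in generation $j$ are $\sigma$ and $\cS$.}
\end{gathered}
\end{equation}
To see this, note that $(\sigma,\cS)$ decides whether generation $j$ is good. For $j'<j$, whether generation $j'$ is good depends only on the values $\lfloor\gamma(s)/T_{j'+1}\rfloor$ at the multiples $s$ of $T_{j'+1}$. These times are multiples of $T_j$, and $\lfloor u/T_{j'+1}\rfloor=\lfloor M^{j'-j}\lfloor u/\tau\rfloor\rfloor$. So $\sigma$ determines these values, which proves \eqref{eq:class}.

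The constraints in \eqref{eq:class} factor over the intervals of generation $j$. Define
\[
\Pi_k=U_Z(\tau)\ind_{S_{k,M-1}}\cdots U_Z(\tau)\ind_{S_{k,1}}\,U_Z(\tau)\ind_{S_{k,0}},\qquad
O_k=\begin{cases}\Pi_k,&k\in\cS,\\ U_Z(T_j)-\Pi_k,&k\notin\cS.\end{cases}
\]
For the class $\Gamma$ with label $(j,\sigma,\cS)$, the semigroup property gives
\begin{equation}\label{eq:factor}
\Psi_\Gamma(Z)=\ind_{\mathcal C_\tau(\sigma_{n_j})}O_{n_j}\cdots\ind_{\mathcal C_\tau(\sigma_1)}O_1\,\delta_x,
\qquad
\|\Psi_\Gamma(Z)\|\le2^{n_j}\prod_{k\in\cS}\|\Pi_k\|\le2^{n_j}.
\end{equation}

It remains to count the classes. The point $\sigma_0$ is fixed by $x$. The number of skeletons obeying the first condition in \eqref{eq:good} is therefore at most
\[
e^{32n_j}\Big(\sum_{u\in\Z^2}e^{-|u|_1/M}\Big)^{n_j}\le\big(9e^{32}M^2\big)^{n_j}.
\]
Allowing for the choice of $\cS$, we get
\begin{equation}\label{eq:count}
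\#\{\text{classes of generation }j\}\le\big(18e^{32}M^2\big)^{n_j}.
\end{equation}

Finally, attach to each class the \emph{tube} $D=\bigcup_{k\in\cS}\bigcup_{i<M}S^+_{k,i}$. By \eqref{eq:good}, every $u\in D$ satisfies $|u-x|_\infty\le(32Mn_j+33)\tau$. Since $Mn_j\tau=t$,
\begin{equation}\label{eq:tube}
D\text{ is a union of at most $65^2Mn_j$ $\tau$-cells},\qquad D\subset\Lambda:=\{u\in\Z^2:|u-x|_\infty\le65t\}.
\end{equation}

\subsection{Local absorption}\label{ssc:absorb}
Under \ref{A2} and \ref{A3} we can make every site of a tube absorbing. Under \ref{A1}, a sparse set of sites must keep a real potential, and we compensate by absorbing more strongly near them. The next definition covers both situations.

Let $v:\Z^2\to\R$ and $\kappa,Q\ge1$. Say that $w:\Z^2\to[0,Q]$ is \emph{$(\kappa,Q)$-observing for $v$} if
\begin{equation}\label{eq:observe}
\|\psi\|^2\le\inner{\psi,w\psi}+\kappa Q\,\|(A+v-E)\psi\|^2
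\end{equation}
for all $E\in\R$ and all $\psi$ in the domain of $v$. The weight $w\equiv1$ is $(1,1)$-observing for every $v$.

\begin{theorem}\label{thm:absorb}
Let $w$ be $(\kappa,Q)$-observing for $v$. Let $0<a\le1$ and $\tau\ge9\sqrt\kappa\,Q/a$. Suppose that $D\subset\Z^2$ contains every site within $\ell^1$ distance $30\tau$ of $S\subset\Z^2$. Then, for $Z=v-\iu(a/\tau)w\ind_D$,
\[
\|U_Z(\tau)\ind_S\|\le e^{-a/10}.
\]
\end{theorem}
The proof is in Appendix~\ref{sec:absorb}. The weights needed under \ref{A1} come from the next proposition, which is proved in Appendix~\ref{sec:aux-proofs}.

\begin{proposition}\label{prop:weights}
Assume \ref{A1} and fix $p\in\N$. There are a regular density $\rho$ with $\supp\rho\subset\supp\mu$ and a constant $\kappa\ge1$, both depending only on $\mu$ and $p$, with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The potential can be realized together with a random set $R\subset\Z^2$ so that, given $R$, the $V_u$ are independent and those with $u\notin R$ have density $\rho$.
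\item Let $\Lambda$ be as in \eqref{eq:tube}, and suppose that $T_J\ge t^{1/2}$. There is a weight $w$, determined by $R$ and vanishing on $R\cap\Lambda$, such that the following hold with probability at least $1-C(\mu,p,J)t^{-p}$. The weight is $(\kappa,t^{1/10})$-observing for every $v:\Z^2\to\supp\mu$, and
\begin{equation}\label{eq:cell-cost}
\sum_{u\in\mathcal C}w(u)^2\le20\tau^2\quad\text{for every $\tau\in\{T_1,\ldots,T_J\}$ and every $\tau$-cell $\mathcal C\subset\Lambda$.}
\end{equation}
\end{enumerate}
\end{proposition}

\subsection{From a real potential to an absorbing one}\label{ssc:shift}
By \eqref{eq:factor}, the sum over a class is a bounded holomorphic function of the potentials in the lower half-plane. We can therefore move the disorder average into that half-plane.

\begin{proposition}\label{prop:shift}
Let $\rho$ be a regular density. There is $C_0=C_0(\rho)>0$ such that, for every integer $P\ge3$, there are $h_P>0$ and $C_P<\infty$ with the following property. If $N\in\N$, $F$ is entire on $\C^N$, $|F|\le1$ on $\C_-^N$, and $h\in[0,h_P]^N$, then
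\begin{equation}\label{eq:shift}
\Big|\int_{\R^N}F(v)\prod_{u=1}^N\rho(v_u)\dd v\Big|
\le e^{C_0\sum_uh(u)^2}\Big(\sup_{v\in(\supp\rho)^N}|F(v-\iu h)|+C_P\sum_uh(u)^P\Big).
\end{equation}
If $\rho$ is Gaussian with variance $\lambda^2$, then \eqref{eq:shift} holds for all $h\in[0,\infty)^N$, with $C_0=1/(2\lambda^2)$ and $C_P=0$.
\end{proposition}
The proof is in Appendix~\ref{sec:aux-proofs}. It matters that $C_0$ does not depend on $P$, because $P$ will be chosen last.

\subsection{Aggregation}\label{ssc:aggregation}
The left sides of \eqref{eq:main-a} and \eqref{eq:main-b} are at most $1$, so it suffices to treat large $t$.

\subsubsection{Step 1: parameters}
In part (a), fix $p$. Under \ref{A1}, take $\rho$, $\kappa$ and $R$ from Proposition~\ref{prop:weights}. Under \ref{A2} or \ref{A3}, let $\rho$ be the density of $\mu$, and put $\kappa=1$ and $R=\emptyset$. With $C_0$ from Proposition~\ref{prop:shift}, choose $a$ and then $M=2^m$ so that
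\begin{equation}\label{eq:parameters}
a=\min\Big\{1,\frac1{4\cdot10^6\,C_0}\Big\},\qquad 36e^{32}M^2e^{-aM/40}\le e^{-1}.
\end{equation}
Let $J=J(m)$. None of these choices depends on $t$. Now set
\[
n=\lceil p\log t\rceil\quad\text{in part (a)},\qquad n=\Big\lfloor\frac{at}{9M^J}\Big\rfloor\quad\text{in part (b)}.
\]
For large $t$ we have $n\ge1$, with $T_J\ge t^{9/10}$ in part (a) and $T_J\ge9/a$ in part (b).

Under \ref{A1}, let $w$ and $\cE$ be the weight and the event in Proposition~\ref{prop:weights}(b), and let $Q=t^{1/10}$. Otherwise let $w\equiv1$ and $Q=1$, and let $\cE$ be the sure event. In every case $\cE$ is determined by $R$, and \eqref{eq:cell-cost} holds on $\cE$. Moreover, $T_J\ge9\sqrt\kappa\,Q/a$ for large $t$.

\subsubsection{Step 2: one class}
Fix $R$ so that $\cE$ occurs. Let $\Gamma$ be a class with label $(j,\sigma,\cS)$ and tube $D$. Put $\tau=T_{j+1}$ and $h=(a/\tau)w\ind_D$. This shift is supported on $D\setminus R$. By \eqref{eq:tube}, \eqref{eq:cell-cost} and \eqref{eq:parameters}, its cost satisfies
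\begin{equation}\label{eq:cost}
C_0\sum_uh(u)^2\le20\cdot65^2\,C_0a^2Mn_j\le aMn_j/40.
\end{equation}
Let $v:\Z^2\to\supp\mu$ and $Z=v-\iu h$. For $k\in\cS$, Theorem~\ref{thm:absorb} applies to each of the $M$ factors $U_Z(\tau)\ind_{S_{k,i}}$ of $\Pi_k$. Since $|\cS|\ge n_j/2$, \eqref{eq:factor} gives
\begin{equation}\label{eq:gain}
\|\Psi_\Gamma(v-\iu h)\|\le2^{n_j}e^{-aMn_j/20}.
\end{equation}

Condition also on the potentials outside $D\setminus R$. For a unit vector $\phi$, apply Proposition~\ref{prop:shift} to $F=2^{-n_j}\inner{\phi,\Psi_\Gamma}$ as a function of the remaining potentials. The bound $|F|\le1$ comes from \eqref{eq:factor}. In part (a) we have $h\le Q/T_J\le t^{-1/2}$, so $h\le h_P$ for any fixed $P$ once $t$ is large. Use \eqref{eq:cost} and \eqref{eq:gain}, integrate out the conditioned potentials, and take the supremum over $\phi$. This yields
\begin{equation}\label{eq:one-class}
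\big\|\E[\Psi_\Gamma(V)\mid R]\big\|\le2^{n_j}e^{-aMn_j/40}+2^{n_j}e^{aMn_j/40}\,C_P|\Lambda|\,t^{-P/2}.
\end{equation}
In part (b) the last term is absent.

\subsubsection{Step 3: all classes}
By Theorem~\ref{thm:straight} and \eqref{eq:long}, the trajectories that belong to no class contribute at most $e^{-19t}$. By \eqref{eq:count} and \eqref{eq:parameters}, the first terms in \eqref{eq:one-class} sum over all classes to at most $\sum_{j\ge0}e^{-nM^j}\le2e^{-n}$. Off $\cE$ we use unitarity. Therefore
\begin{equation}\label{eq:total}
\big\|\E\,e^{-\iu tH}\delta_x\big\|\le\IP(\cE^c)+e^{-19t}+2e^{-n}
+C_P|\Lambda|\,t^{-P/2}\sum_{j<J}\big(36e^{32}M^2e^{aM/40}\big)^{n_j}.
\end{equation}
In part (b) the first and last terms vanish, and we obtain \eqref{eq:main-b} with $c=a/(9M^J)$.

In part (a) the first three terms are $O(t^{-p})$. We have $n_j\le M^J(p\log t+1)$ and $|\Lambda|=O(t^2)$. Hence, for large $t$, the last term is at most $C_Pt^{C_1-P/2}$, where $C_1$ depends on $\mu$ and $p$ but not on $P$. Choosing $P\ge2(C_1+p)$ proves \eqref{eq:main-a}.

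\subsubsection{Step 4: from time to energy}
Put $K_t(y,x)=\E\inner{\delta_y,e^{-\iu tH}\delta_x}$. Then $K_t(x,x)=\int e^{-\iu tE}\nu_x(\mathrm dE)$ and $K_{-t}(x,x)=\overline{K_t(x,x)}$. By Fourier inversion, $\nu_x$ has the density
\[
E\mapsto\frac1{2\pi}\int_\R e^{\iu tE}K_t(x,x)\dd t.
\]
By \eqref{eq:main-a}, this integral may be differentiated any number of times, with bounded derivatives. By \eqref{eq:main-b}, in the Gaussian case it converges locally uniformly for $|\im E|<c$. This proves Theorem~\ref{thm:main}.\qed

\begin{proof}[Proof of Corollary~\ref{cor:green}]
For $\im z>0$ we have $G_z(y,x)=\iu\int_0^\infty e^{\iu zt}K_t(y,x)\dd t$. Let $r=|x-y|_1$. For $t\le r/22$, Lemma~\ref{lem:speed}(a) gives $|K_t(y,x)|\le e^{11t-r}\le e^{-r/2}$. For $t>r/22$, use \eqref{eq:main-a} with $p+k+1$ in place of $p$, or use \eqref{eq:main-b}. The two cases give, respectively,
\[
\int_0^\infty t^k|K_t(y,x)|\dd t\le C(1+r)^{-p},\qquad
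\int_0^\infty e^{ct/2}|K_t(y,x)|\dd t\le Ce^{-cr/44}.
\]
All the assertions follow by dominated convergence.
\end{proof}

\section*{AI usage statement}
This paper was written by Claude, an AI system, and has not been independently checked. Apart from \citet{bk}, the earlier work is cited from memory, and recent preprints on the density of states may have been missed.

\appendix
\section*{Organization of the appendix}
Appendix~\ref{sec:straight} finds a good generation for each trajectory, and Appendix~\ref{sec:absorb} proves the absorption estimate. Appendix~\ref{sec:aux} states four elementary lemmas. Appendix~\ref{sec:aux-proofs} proves the three that are not quoted, together with Propositions~\ref{prop:weights} and~\ref{prop:shift}.

\section{Proof of Theorem \ref{thm:straight}}\label{sec:straight}
There are three steps. The first two resemble Lemma A.1 and \S A.4 of \citet{bk}.
\begin{itemize}
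\item \textbf{Haar coordinates} (\S\ref{ssc:haar}): an interval that is not straight carries a large Haar coefficient.
\item \textbf{The bitwise martingale} (\S\ref{ssc:bits}): up to fair signs and normalization, these coefficients are the increments of a martingale that is bounded in $L^1$.
\item \textbf{Counting generations} (\S\ref{ssc:generations}): each generation that is not good increases a bounded quantity by a fixed amount.
\end{itemize}
Fix $\gamma$ with $\len(\gamma)\le30t$. Since $|\lfloor u/\tau\rfloor-\lfloor u'/\tau\rfloor|_1\le|u-u'|_1/\tau+2$, the sum in \eqref{eq:good} is at most $30Mn_j+2n_j$. So the first condition in \eqref{eq:good} holds in every generation, and only the second needs attention.

\subsection{Preliminaries: Haar coordinates}\label{ssc:haar}
A \emph{dyadic interval of level $b$} is obtained from an interval of generation $0$ by $b$ bisections. Generation $j$ is thus level $mj$. For a dyadic interval $I=[s,s']$ of level $b<mJ$, put
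\[
\Delta(I)=\gamma(s')-2\gamma\Big(\frac{s+s'}2\Big)+\gamma(s).
\]
This is the sum of the increments of $\gamma$ on the right half of $I$ minus their sum on the left half. It is therefore a scaled Haar coordinate of the sequence of increments. Let $\theta=2/(mM)\le1$.

\begin{lemma}\label{lem:haar}
If an interval $I$ of generation $j<J$ is not straight, then it contains a dyadic interval $I'$ of some level $b$, with $mj\le b<m(j+1)$, such that $|\Delta(I')|>\theta|I'|$.
\end{lemma}
\begin{proof}
Suppose that there is no such $I'$, and put $\tau=T_{j+1}$. Then $|\Delta(I')|\le\theta M\tau=2\tau/m$ for all dyadic $I'\subset I$ at these $m$ levels. Let $\gamma_b$ be the piecewise affine function on $I$ that agrees with $\gamma$ at the endpoints of the intervals of level $b$. On such an interval $I'$, the maximum of $|\gamma_{b+1}-\gamma_b|$ is $|\Delta(I')|/2$. Summing over the levels gives
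\[
\sup_I|\gamma_{m(j+1)}-\gamma_{mj}|\le\tau.
\]
Thus, at each multiple of $\tau$ in $I$, the trajectory is within distance $\tau$ of its chord $\gamma_{mj}$. Divide by $\tau$, and take integer parts of this position and of the two endpoints. All rounding errors lie in $[0,1)^2$, so the deviation from the chord changes by at most $1$ in each coordinate. This gives \eqref{eq:straight}, a contradiction.
\end{proof}

\subsection{The bitwise martingale}\label{ssc:bits}
Let $\xi$ be uniform on $[0,t)$, and write
\[
\xi/T_0=\beta_0+\sum_{b\ge1}2^{-b}\beta_b.
\]
Here $\beta_0$ is uniform on $\{0,\ldots,n-1\}$, the $\beta_b$ with $b\ge1$ are fair bits, and all are independent. In this appendix, $\IP$ and $\E$ refer to $\xi$. The $\sigma$-field $\cG_b$ generated by $\beta_0,\ldots,\beta_b$ determines the dyadic interval $I_b=[s,s']$ of level $b$ that contains $\xi$. Define
\[
Y_b=\frac{\gamma(s')-\gamma(s)}{|I_b|}\quad(b\le mJ),\qquad d_b=\frac{\Delta(I_b)}{|I_b|}\quad(b<mJ).
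\]
Evaluating $Y_{b+1}$ on the two halves of $I_b$ gives
\begin{equation}\label{eq:bitwise}
Y_{b+1}-Y_b=(2\beta_{b+1}-1)\,d_b.
\end{equation}
The vector $d_b$ is $\cG_b$-measurable, and the sign is independent of $\cG_b$. By the triangle inequality,
\begin{equation}\label{eq:L1}
\E|Y_b|\le\len(\gamma)/t\le30.
\end{equation}

\subsection{Counting generations, and the conclusion}\label{ssc:generations}
Let $\Phi(y)=(1+|y|^2)^{1/2}$ on $\R^2$, and let $L=60mM$. The eigenvalues of the Hessian of $\Phi$ are $\Phi^{-1}$ and $\Phi^{-3}$. For a unit vector $e$, the function $s\mapsto\Phi(y+se)+\Phi(y-se)$ is even and convex, so it is nondecreasing for $s\ge0$. Also, $\Phi(y\pm se)\le L+2$ when $|y|\le L$ and $0\le s\le\theta$. It follows that
\[
\frac{\Phi(y+d)+\Phi(y-d)}2-\Phi(y)\ge\frac{\theta^2}{2(L+2)^3}\,\ind\{|y|\le L,\ |d|>\theta\}.
\]
Together with \eqref{eq:bitwise}, this gives
\begin{equation}\label{eq:increment}
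\E\Phi(Y_{b+1})-\E\Phi(Y_b)\ge\frac{\theta^2}{2(L+2)^3}\,\IP\big(|Y_b|\le L,\ |d_b|>\theta\big).
\end{equation}

Suppose that generation $j$ is not good. Then more than half of its intervals are not straight. In each of them, the interval $I'$ from Lemma~\ref{lem:haar} occupies a fraction at least $2/M$. Hence, with probability at least $1/M$, we have $|d_b|>\theta$ for some $b$ with $mj\le b<m(j+1)$. By \eqref{eq:L1}, the probability that $|Y_b|>L$ for some such $b$ is at most $30m/L=1/(2M)$. Summing \eqref{eq:increment} over these levels yields
\[
\E\Phi(Y_{m(j+1)})-\E\Phi(Y_{mj})\ge\frac{\theta^2}{4M(L+2)^3}.
\]
On the other hand, $1\le\E\Phi(Y_b)\le31$ for every $b$, by \eqref{eq:L1}. So some generation $j<J$ is good as soon as
\[
J>120M(L+2)^3\theta^{-2}.
\]
The right side depends only on $m$.\qed

\section{Proof of Theorem \ref{thm:absorb}}\label{sec:absorb}
Put $\eps=a/\tau$ and $H_v=A+v$. The lower bound on $\tau$ implies
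\begin{equation}\label{eq:tau}
2\kappa Q^2\eps^2\le1,\qquad \pi^2\kappa Q/\tau^2\le1/8,\qquad 4e^{-30\tau}\le a/50.
\end{equation}

\subsection{Absorption on the whole lattice}
Let $Z'=v-\iu\eps w$. Take a unit vector $\psi_0$ in the domain of $v$, and set $\psi_s=U_{Z'}(s)\psi_0$ and $\zeta=\|\psi_\tau\|^2$. Then $\iu\partial_s\psi_s=(H_v-\iu\eps w)\psi_s$. Therefore
\begin{equation}\label{eq:loss}
\zeta\le\|\psi_s\|^2\le1\quad(0\le s\le\tau),\qquad 1-\zeta=2\eps X,\quad\text{where }X=\int_0^\tau\inner{\psi_s,w\psi_s}\dd s.
\end{equation}
Let $\chi(s)=\sin(\pi s/\tau)$. Define $\phi_s=\chi(s)\psi_s$ on $[0,\tau]$ and $\phi_s=0$ elsewhere, and let
\[
\widehat\phi(E)=(2\pi)^{-1/2}\int e^{\iu Es}\phi_s\dd s.
\]
Because $\chi$ vanishes at $0$ and $\tau$, the function $(H_v-E)\widehat\phi(E)$ is the Fourier transform of
\[
H_v\phi_s-\iu\partial_s\phi_s=\iu\big(\eps\chi(s)w\psi_s-\chi'(s)\psi_s\big)\ind\{0\le s\le\tau\}.
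\]
Apply \eqref{eq:observe} to $\widehat\phi(E)$, integrate over $E$, and use Plancherel's theorem. We have $\int_0^\tau\chi^2=\tau/2$, $\int_0^\tau(\chi')^2=\pi^2/(2\tau)$ and $\|w\psi\|^2\le Q\inner{\psi,w\psi}$. Hence
\[
\frac{\tau\zeta}2\le X+2\kappa Q\Big(\eps^2QX+\frac{\pi^2}{2\tau}\Big)\le2X+\frac\tau8,
\]
where the second inequality uses \eqref{eq:tau}. Multiplying by $\eps$ and using \eqref{eq:loss} gives $a\zeta/2\le1-\zeta+a/8$. Thus
\[
\zeta\le\frac{1+a/8}{1+a/2}\le1-\frac a4.
\]
The domain of $v$ is dense, so $\|U_{Z'}(\tau)\|\le e^{-a/8}$.

\subsection{Restriction to a neighborhood}
The potentials $Z$ and $Z'$ agree on $D$. By Lemma~\ref{lem:speed}(b) and \eqref{eq:tau},
\[
\|U_Z(\tau)\ind_S\|\le e^{-a/8}+4e^{-30\tau}\le e^{-a/8}+a/50\le e^{-a/10}.
\]
The last step holds because $e^{-a/10}-e^{-a/8}\ge(a/40)e^{-1/8}\ge a/50$.\qed

\section{Auxiliary results}\label{sec:aux}
\subsection{Auxiliary results for Theorems \ref{thm:main} and \ref{thm:absorb}}\label{ssc:aux-main}
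\begin{lemma}[Finite speed]\label{lem:speed}
Let $Z,Z':\Z^2\to\C_-$ and $s\ge0$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For every $x$, we have $\sum_ye^{|y-x|_1}|U_Z(s)(y,x)|\le e^{11s}$.
\item If $Z=Z'$ at all sites within $\ell^1$ distance $30s$ of $S$, then $\|(U_Z(s)-U_{Z'}(s))\ind_S\|\le4e^{-30s}$.
\end{enumerate}
\end{lemma}

\subsection{Auxiliary results for Proposition \ref{prop:weights}}\label{ssc:aux-weights}
\begin{lemma}\label{lem:minorant}
Assume \ref{A1}. For every $\eta\in(0,1)$ there are a $C_c^\infty$ probability density $\rho$ and a probability measure $\mu'$ such that
\begin{equation}\label{eq:split}
\mu(\mathrm dv)=(1-\eta)\rho(v)\dd v+\eta\,\mu'(\mathrm dv).
\end{equation}
\end{lemma}

For $B>0$, put $\kappa=5(2B+5)^2$ and $\cP=\{e_1,2e_1,e_1+e_2,e_1-e_2\}$. Let $R_0\subset\Z^2$ be finite. A \emph{chain of length $k\ge0$ from $u$} is a sequence $u=y_0,y_1,\ldots,y_k$ with $y_i\in R_0$ and $y_i-y_{i-1}\in\cP$ for all $i\ge1$. The first coordinate increases along a chain, so its sites are distinct. Define
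\begin{equation}\label{eq:q}
q(u)=\sum_{k\ge0}\kappa^k\,\#\{\text{chains of length $k$ from $u$}\}.
\end{equation}

\begin{lemma}[Unique continuation]\label{lem:uc}
If $Q\ge\max q$, then $q\ind_{\Z^2\setminus R_0}$ is $(\kappa,Q)$-observing for every $v:\Z^2\to[-B,B]$.
\end{lemma}

\begin{lemma}[Bounded differences; \citealp{mcdiarmid}]\label{lem:mcd}
Let $f$ be a function of at most $N$ independent random variables. Suppose that changing any one of them changes $f$ by at most $b$. Then $\IP(f\ge\E f+s)\le\exp(-2s^2/(Nb^2))$ for every $s>0$.
\end{lemma}

\section{Proofs of auxiliary results}\label{sec:aux-proofs}
\subsection{Proofs of results in \S\ref{ssc:aux-main}}
\begin{proof}[Proof of Lemma~\ref{lem:speed}]
We use the Dyson series
\[
U_Z(s)=\sum_{k\ge0}(-\iu)^k\int_{0\le s_1\le\cdots\le s_k\le s}e^{-\iu(s-s_k)Z}A\cdots Ae^{-\iu(s_2-s_1)Z}Ae^{-\iu s_1Z}\dd s_1\cdots\mathrm ds_k.
\]
The exponentials are diagonal, with entries of modulus at most $1$. So the $(y,x)$ entry of the $k$th term is bounded by $s^k/k!$ times the number of nearest-neighbor walks of $k$ steps from $x$ to $y$. The sum in (a) is thus at most $\sum_k(4es)^k/k!\le e^{11s}$.

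In (b), the terms with $k\le30s$ in the two series agree on vectors supported in $S$. For $k>30s$, each term has norm at most $(4s)^k/k!\le(4es/k)^k\le e^{-k}$, because $4e^2<30$. The tail of each series therefore has norm at most $2e^{-30s}$.
\end{proof}

\subsection{Proofs of results in \S\ref{ssc:aux-weights}}
\begin{proof}[Proof of Lemma~\ref{lem:minorant}]
Let $f$ be the density of $\mu$. On each half-open dyadic interval of length $2^{-k}$, replace $f$ by its infimum there. The resulting step functions increase to $f$ at every continuity point of $f$. By monotone convergence, one of them has integral greater than $1-\eta$. Replace each of its finitely many nonzero steps by a smooth bump lying beneath it. This gives $g\in C_c^\infty$ with $0\le g\le f$ and $\int g\ge1-\eta$. Then $\rho=g/\int g$ satisfies $(1-\eta)\rho\le f$, which is equivalent to \eqref{eq:split}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:uc}]
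Put $f=(A+v-E)\psi$. If $|E|>B+5$, then $\|\psi\|\le\|f\|$, and \eqref{eq:observe} holds. Suppose that $|E|\le B+5$. The equation for $f(y-e_1)$ involves $\psi(y)$, with a coefficient of modulus $1$, and the four values of $\psi$ on $y-\cP$, with coefficients of modulus at most $2B+5$. Solving for $\psi(y)$ and applying the Cauchy--Schwarz inequality gives
\[
|\psi(y)|^2\le\kappa|f(y-e_1)|^2+\kappa\sum_{u\in y-\cP}|\psi(u)|^2.
\]
Multiply by $q(y)$ and sum over $y\in R_0$. Splitting each chain at its first step shows that $\kappa\sum_{y\in R_0\cap(u+\cP)}q(y)=q(u)-1$. Hence
\[
\sum_{y\in R_0}q(y)|\psi(y)|^2\le\kappa Q\|f\|^2+\sum_{u\in\Z^2}(q(u)-1)|\psi(u)|^2.
\]
This rearranges to $\|\psi\|^2\le\sum_{u\notin R_0}q(u)|\psi(u)|^2+\kappa Q\|f\|^2$.
\end{proof}

\subsection{Proofs of the propositions in Section \ref{sec:proof}}
\begin{proof}[Proof of Proposition~\ref{prop:weights}]
Choose $B$ with $\supp\mu\subset[-B,B]$, and set
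\[
\kappa=5(2B+5)^2,\qquad r=10(p+2),\qquad\eta=\eta(p,B)=(8\kappa)^{-r}.
\]
Take $\rho$ and $\mu'$ from Lemma~\ref{lem:minorant}. Put each site in $R$ independently with probability $\eta$. Given $R$, draw the potentials independently, from $\mu'$ on $R$ and from $\rho$ off $R$. This proves (a).

For (b), we may assume that $t$ is large. Define $q$ by \eqref{eq:q} with $R_0=R\cap\Lambda$, and let $w=q\ind_{\Z^2\setminus R_0}$. There are $4^k$ candidates for a chain of length $k$ from $u$, and each is a chain with probability at most $\eta^k$. By Minkowski's inequality,
\begin{equation}\label{eq:q-moment}
\big(\E\,q(u)^r\big)^{1/r}\le\sum_{k\ge0}\big(4\kappa\eta^{1/r}\big)^k=2.
\end{equation}
We have $q(u)=1$ unless $u$ is within $\ell^1$ distance $2$ of $\Lambda$. Markov's inequality and a union bound therefore give
\begin{equation}\label{eq:q-max}
\IP(\max q>t^{1/10})\le Ct^2\,2^rt^{-r/10}=C2^rt^{-p}.
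\end{equation}
Outside this event, Lemma~\ref{lem:uc} shows that $w$ is $(\kappa,t^{1/10})$-observing.

It remains to prove \eqref{eq:cell-cost}. Let $\widehat q(u)$ be the minimum of $t^{1/10}$ and the sum in \eqref{eq:q} restricted to $k\le\log t$. If $\max q\le t^{1/10}$, then no chain is longer than $\log t$, and so $\widehat q=q$. Fix a $\tau$-cell $\mathcal C$ with $\tau\ge t^{1/2}$, and let $f=\sum_{u\in\mathcal C}\widehat q(u)^2$. By \eqref{eq:q-moment}, $\E f\le16\tau^2$.

The value $\widehat q(u)$ depends only on the indicators $\ind\{y\in R\}$ with $|y-u|_\infty\le2\log t$. Hence $f$ depends on at most $(\tau+1+4\log t)^2\le4\tau^2$ indicators. Changing one of them changes $f$ by at most $(4\log t+1)^2t^{1/5}$. Lemma~\ref{lem:mcd} gives
\[
\IP(f>20\tau^2)\le\exp\Big(-\frac{8\tau^2}{(4\log t+1)^4\,t^{2/5}}\Big)\le e^{-\sqrt t}.
\]
At most $J|\Lambda|$ cells appear in \eqref{eq:cell-cost}. A union bound over them, together with \eqref{eq:q-max}, proves (b).
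\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:shift}]
For Gaussian $\rho$, Cauchy's theorem moves the $u$th contour to $\R-\iu h(u)$. The claim then follows from the identity $|\rho(v-\iu h)|=e^{h^2/(2\lambda^2)}\rho(v)$ for real $v$ and $h$.

For a general regular $\rho$, first let $N=1$. We use the standard almost analytic extension
\[
\rho_h(v)=\sum_{k=0}^{P-1}\frac{(-\iu h)^k}{k!}\rho^{(k)}(v),\qquad
(\partial_h+\iu\partial_v)\rho_h=\iu\,\frac{(-\iu h)^{P-1}}{(P-1)!}\rho^{(P)}.
\]
The function $g(h)=\int F(v-\iu h)\rho_h(v)\dd v$ is continuous on $[0,\infty)$. For $h>0$, Cauchy's estimate gives $|F'(v-\iu h)|\le1/h$, so we may differentiate under the integral. Each $\rho^{(k)}$ vanishes at infinity, since it and its derivative are integrable. Integration by parts now gives
\[
g'(h)=\int F(v-\iu h)\,(\partial_h+\iu\partial_v)\rho_h(v)\dd v.
\]
Consequently, with $C_P=\|\rho^{(P)}\|_{L^1}/P!$,
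\begin{equation}\label{eq:one-shift}
\Big|\int F(v)\rho(v)\dd v-\int F(v-\iu h)\rho_h(v)\dd v\Big|\le C_Ph^P.
\end{equation}

Where $\rho>0$ we have $|\rho-\iu h\rho'|\le\rho+h^2(\rho')^2/(2\rho)$, and where $\rho=0$ we have $\rho'=0$. Put
\[
C_0=1+\frac12\int_{\{\rho>0\}}\frac{(\rho')^2}\rho+\frac12\|\rho''\|_{L^1}.
\]
Choose $h_P>0$ so small that $\sum_{k=3}^{P-1}h^k\|\rho^{(k)}\|_{L^1}/k!\le h^2$ for $0\le h\le h_P$. For such $h$,
\begin{equation}\label{eq:mass}
\|\rho_h\|_{L^1}\le1+C_0h^2\le e^{C_0h^2}.
\end{equation}

For general $N$, apply \eqref{eq:one-shift} to one coordinate at a time. The other coordinates always lie in $\C_-$, so the bound $|F|\le1$ remains available. By \eqref{eq:mass}, the error made at coordinate $u$ is at most $C_Ph(u)^P\exp(C_0\sum_{u'}h(u')^2)$. After the last step we are left with
\[
\int_{\R^N}F(v-\iu h)\prod_u\rho_{h(u)}(v_u)\dd v.
\]
Each $\rho_{h(u)}$ is supported in $\supp\rho$, so one more use of \eqref{eq:mass} proves \eqref{eq:shift}.
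\end{proof}

\end{document}
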